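\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark*}{Remark}
\newtheorem*{assumption*}{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\oR}{\overline R}
\renewcommand{\d}{\,\mathrm d}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cp}{Cap}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\pv}{p.v.}

\begin{document}

\title[Harnack inequalities for nonsymmetric forms]{A necessary and sufficient condition for Harnack inequalities for nonsymmetric forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

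\begin{abstract}
Let $L$ be a local or nonlocal Markov operator on a doubling metric measure space. Assume G\aa rding's inequality, a Poincar\'e inequality and a bound on long jumps, but no symmetry. We prove that the weak parabolic Harnack inequality holds if and only if every ball admits a cutoff function $\tau$ for which the mean of $|L\tau|$ has the size dictated by scaling. This condition is an upper bound for a capacity. It implies H\"older estimates. For diffusions and nearest neighbor chains it is equivalent to the full parabolic Harnack inequality. The constants do not depend on a sector condition, and the measure need not be invariant. Thus the resistance conjecture of Grigor'yan, Hu and Lau remains true without symmetry. In particular, these estimates pass from a symmetric form to all of its coercive sectorial perturbations that satisfy the same ellipticity assumptions.
\end{abstract}

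\maketitle

\section{Introduction}

We study Harnack inequalities and H\"older estimates for parabolic equations governed by nonsymmetric Markov operators. The model case is an operator of order $\alpha$,
\begin{equation}\label{eq:op}
-Lu(x)=2\pv\int_{\R^d}(u(x)-u(y))K(x,y)\d y,\qquad \cE(u,v)=(-Lu,v),
\end{equation}
whose kernel $K=K_s+K_a\ge0$ has a symmetric part $K_s$ and an antisymmetric part $K_a$. Kassmann and Weidner \cite{KW1} prove a weak Harnack inequality and H\"older estimates when $K_a$ is of lower order. Imbert and Silvestre \cite{IS} prove them when $K_a$ obeys pointwise cancellation conditions. Neither class contains the other. For second order operators there is a long list of admissible classes of drifts, each with its own proof. We ask for the exact condition. In the presence of G\aa rding's inequality, it turns out to be an upper bound for the capacity of balls.

The proof does not use Euclidean geometry, so we work in the following setting. Let $X$ be a metric space whose closed balls are compact, and let $\mu$ be a Radon measure with full support. We write $\mathrm dx$ for $\mathrm d\mu(x)$, and $[v]_B$ for the mean of $v$ over $B$. Let $K:X\times X\to[0,\infty)$ be measurable. Let $(\cE^s,\cF)$ be a regular symmetric Dirichlet form on $L^2(\mu)$ with
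\[
\cE^s(u,u)=\Gamma(u)(X),\qquad \Gamma(u)(\mathrm dx)=\Gamma^c(u)(\mathrm dx)+\Big(\int(u(x)-u(y))^2K(x,y)\d y\Big)\mathrm dx .
\]
Here $\Gamma^c$ is the energy measure of the strongly local part, which may vanish. Put $\cF_b=\cF\cap L^\infty$ and $\cF_U=\{v\in\cF:v=0\text{ a.e.\ outside }U\}$.

Let $\cE$ be a continuous bilinear form on $\cF$ with diffusion part $\Gamma^c$, jumping kernel $K$ and no killing. This means that for $u,v\in\cF_b$ and $\Phi\in C^2(\R)$ with $\Phi(0)=0$,
\begin{multline}\label{eq:chain}
\cE(u,\Phi'(u)v)-\cE(\Phi(u),v)=\int v\,\Phi''(u)\d\Gamma^c(u)\\
+2\iint v(x)\big[\Phi(u(y))-\Phi(u(x))-\Phi'(u(x))(u(y)-u(x))\big]K(x,y)\d y\d x,
\end{multline}
and that, whenever $\supp v$ is compact and $u$ is constant near it,
\begin{equation}\label{eq:local}
\cE(u,v)=2\iint(u(x)-u(y))v(x)K(x,y)\d y\d x .
\end{equation}
These identities hold for \eqref{eq:op}, for $\dv(a\nabla u)+b\cdot\nabla u$, and for Markov chains. They do not see the drift. The form $\cE^s$ satisfies them with the kernel $K_s$.

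\subsection{Main results}
Fix $\alpha>0$, $\Lambda\ge1$ and $\oR\in(0,\infty]$. Let $L$ be the operator of $\cE$ and put $I_R(t_0)=(t_0-R^\alpha,t_0+R^\alpha)$. For finite $R\le\oR$ we consider
\begin{equation}\label{PDE}\tag{PDE}
\partial_tu-Lu=f\quad\text{in }I_R(t_0)\times B_{2R}.
\end{equation}
The assumptions in the next theorem are stated in Section \ref{sec:ass}.

\begin{theorem}\label{thm:main}
Assume \eqref{VD}, \eqref{Tail}, \eqref{Poinc} and \eqref{Gard}. The following are equivalent.
\begin{itemize}
\item[(i)] Condition \eqref{Cap} holds.
\item[(ii)] (weak Harnack inequality) There are $C,p>0$ such that every nonnegative supersolution to \eqref{PDE}, in any such cylinder, satisfies
\begin{equation}\label{eq:wHI}
\sup_{t_0-R^\alpha<s<t_0}[u(s)^p]_{B_{R/2}}^{1/p}\le C\Big(\inf_{(t_0+R^\alpha/2,\,t_0+R^\alpha)\times B_{R/2}}u+R^\alpha\|f\|_\infty\Big).
\end{equation}
\end{itemize}
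They imply:
\begin{itemize}
\item[(iii)] (H\"older estimate) There are $C,\gamma>0$ such that every solution to \eqref{PDE} with $f=0$ satisfies, for a.e.\ $(t,x),(s,y)\in I_{R/2}(t_0)\times B_R$,
\[
|u(t,x)-u(s,y)|\le C\|u\|_{L^\infty(I_R(t_0)\times X)}\Big(\frac{\dist(x,y)+|t-s|^{1/\alpha}}R\Big)^\gamma .
\]
\end{itemize}
Suppose in addition that $K=0$, or that $X$ is a graph and $K$ is supported on its edges. Then (i) is also equivalent to:
\begin{itemize}
\item[(iv)] (Harnack inequality) There is $C>0$ such that every nonnegative solution to \eqref{PDE} with $f=0$ satisfies
\[
\sup_{(t_0-R^\alpha/2,\,t_0)\times B_{R/4}}u\le C\inf_{(t_0+R^\alpha/2,\,t_0+R^\alpha)\times B_{R/4}}u .
\]
\end{itemize}
In each implication, the constants depend only on $\alpha$, $\Lambda$ and the constants of the statement assumed. They do not depend on the norm of $\cE$ as a form on $\cF$.
\end{theorem}

Condition \eqref{Cap} is stable under perturbation. Put $\|v\|_*^2=\cE^s(v,v)+\oR^{-\alpha}\|v\|_2^2$.

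\begin{theorem}\label{thm:stab}
Let $\cE$ and $\cE'$ be two forms as above on the same domain $\cF$, each with its own diffusion part and jumping kernel. Assume that both satisfy \eqref{VD}, \eqref{Tail}, \eqref{Poinc} and \eqref{Gard}. Assume that $\cE^s(v,v)\le\Lambda\cE'^s(v,v)$ and that, for some $\kappa\in[-\Lambda,\Lambda]$,
\[
|\cE'(u,v)-\kappa\cE(u,v)|\le\Lambda\|u\|_*\|v\|_*,\qquad u,v\in\cF .
\]
If the weak Harnack inequality holds for $\cE$, then it holds for $\cE'$, and so do the other conclusions of Theorem \ref{thm:main}.
\end{theorem}

\begin{remark*}
Let the four standing assumptions hold.
\begin{itemize}
\item[(i)] The weak Harnack inequality always passes from $\cE$ to $\cE^s$. It passes from $\cE^s$ to $\cE$ under the sector condition
\begin{equation}\label{eq:sector}
|\cE(u,v)|\le\Lambda\|u\|_*\|v\|_* .
\end{equation}
So the hypotheses of the Lax--Milgram lemma suffice for regularity, and no structure of the antisymmetric part is needed. The sector condition is not necessary, see Section \ref{sec:diff}.
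\item[(ii)] If $\mu$ is invariant, that is $\cE(v,v)=\cE^s(v,v)$, then the dual form is $2\cE^s-\cE$. The choice $\kappa=-1$ shows that Harnack inequalities are preserved under time reversal.
\item[(iii)] For \eqref{eq:op} with $\alpha<1$, condition \eqref{Cap} is automatic. For $1\le\alpha<2$ it follows from \eqref{eq:sector}, and also from a cancellation condition in the mean. See Proposition \ref{prop:jump}.
\item[(iv)] We do not treat time-dependent coefficients, nor the dual equation when $\mu$ is not invariant. In \cite{KW1} the weak Harnack inequality has exponent $1$. That exponent is false in the present generality, see Section \ref{sec:sharp}.
\end{itemize}
\end{remark*}

\subsection{Discussion of assumptions}\label{sec:ass}
Balls are open and have arbitrary centers. For a ball $B$ we put
\[
\cE^\wedge_B(v)=\Gamma^c(v)(B)+\int_B\int_B(v(x)-v(y))^2\big(K(x,y)\wedge K(y,x)\big)\d y\d x\le\Gamma(v)(B).
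\]

\begin{assumption*}
For all $x\in X$ and $v\in\cF$:
\begin{align}
\mu(B_{2r})&\le\Lambda\mu(B_r),&&r>0,\label{VD}\tag{VD}\\
\int_{X\setminus B_r(x)}K_s(x,y)\d y&\le\Lambda r^{-\alpha},&&r\le\oR,\label{Tail}\tag{Tail}\\
\int_{B_r}(v-[v]_{B_r})^2\d x&\le\Lambda r^\alpha\cE^\wedge_{B_r}(v),&&r\le\oR,\label{Poinc}\tag{Poinc}\\
\cE(v,v)&\ge\Lambda^{-1}\cE^s(v,v)-\tfrac12\oR^{-\alpha}\|v\|_2^2.\label{Gard}\tag{G\aa rd}
\end{align}
\end{assumption*}

\begin{assumption*}[Cap]
There is $C>0$ such that for every ball $B_r$ with $r\le\oR$ there is $\tau\in\cF_{B_{2r}}$ with $0\le\tau\le1$, $\tau=1$ on $B_r$, and
\begin{equation}\label{Cap}\tag{Cap}
|\cE(\tau,v)|\le Cr^{-\alpha}\mu(B_r)\|v\|_\infty\qquad\text{for all bounded }v\in\cF_{B_{2r}}.
\end{equation}
\end{assumption*}

In other words, $L\tau$ is a measure in $B_{2r}$ of total variation at most $Cr^{-\alpha}\mu(B_r)$. If $\tau$ is the equilibrium potential, this total variation is the capacity of $B_r$ in $B_{2r}$. By Lemma \ref{lem:cap}, for symmetric forms \eqref{Cap} is equivalent to the usual bound $\cE^s(\tau,\tau)\le Cr^{-\alpha}\mu(B_r)$.

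Let us compare with \cite{KW1}, taking $\Omega=\R^d$ there. Assumption (Cutoff) of that paper gives \eqref{Tail}. Its assumptions (K2) and (Poinc) give our \eqref{Poinc}. Its main assumption (K1) asks that $\int K_a(\cdot,y)^2/J(\cdot,y)\d y$ belongs to $L^\theta$, $\theta\ge d/\alpha$, for a suitable symmetric kernel $J$. Together with the Sobolev inequality, the global version of (K1) gives \eqref{Gard} and \eqref{eq:sector} for some $\oR>0$, hence \eqref{Cap}.

G\aa rding's inequality restricts only the divergence of the drift, and only from one side. It holds with $\oR=\infty$ whenever $\mu$ is invariant.

\subsection{Strategy of proof}
The usual method tests the equation with $\tau^2u^q$ and absorbs the antisymmetric terms. Under \eqref{Cap} we cannot absorb them. We can only bound the energy of a solution by its supremum, and this cannot be iterated. Three observations replace the Caccioppoli inequality.

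First, if $u$ and $\phi$ are potentials of nonnegative measures, then $\cE(u,\phi)$ and $\cE(\phi,u)$ are both nonnegative. Each is therefore bounded by their sum, which involves only the symmetric part of $\cE$. It follows that the energy of a bounded supersolution on any set is bounded by the capacity of that set.

Second, by the maximum principle, the capacity of a sublevel set inside a ball is controlled by its trace on the boundary sphere. The Poincar\'e inequality lets us cover a small sublevel set by small balls whose capacities are almost bounded by the energy. A ball of radius $\rho$ meets a random sphere with probability of order $\rho$. This gain yields a superlinear recursion for the energy, and so a pointwise lower bound.

Third, a Laplace transform in time reduces the parabolic logarithmic estimate to the first observation.

\subsection{Related literature}
For symmetric diffusions and chains with $\alpha=2$, the parabolic Harnack inequality was characterized by Grigor'yan, Saloff-Coste and Delmotte \cite{Gri,SC,Del}. For general $\alpha$ and for jump processes, the characterizations in \cite{BB,GHL,CKW} use cutoff Sobolev inequalities or generalized capacities. Grigor'yan, Hu and Lau \cite{GHL} conjectured that a plain capacity bound is enough. Eriksson-Bique \cite{EB} proved this for symmetric local forms by deriving the cutoff Sobolev inequality. His theorem and \cite{KW1} are the closest earlier results. Our proof uses neither that inequality nor a minimizing property of solutions.

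For nonsymmetric forms, earlier results give sufficient conditions. For second order operators see \cite{Sta,AS,Osa,NU,SSSZ,KS}. Their form boundedness is characterized in \cite{MV}. Lierl and Saloff-Coste \cite{LSC} treat local Dirichlet spaces under structural inequalities for the antisymmetric part. Deuschel and Kumagai \cite{DK} treat chains with a bounded cycle decomposition. For nonlocal operators see \cite{IS,KW1,KW2}. Capacities of nonreversible chains are studied in \cite{GL}.

Several of our tools are known. The covering in Step 1 of Lemma \ref{lem:rec} is the classical comparison of capacity and Hausdorff content, see \cite{HK}. The choice of a good sphere is familiar for equations with drift, see \cite{AD} and the references there. The last section of the proof of \eqref{eq:wHI} uses Moser's logarithm, and local clustering as in \cite{DGV}. The oscillation decay follows \cite{Sil,FK}.

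\subsection{Outline}
Section \ref{sec:prelim} defines solutions and collects standard facts. Section \ref{sec:cap} contains the main argument. Sections \ref{sec:wHI} and \ref{sec:pointwise} prove the theorems. Section \ref{sec:ex} gives examples.

\section{Preliminaries}\label{sec:prelim}

In Sections \ref{sec:prelim}--\ref{sec:pointwise} we assume \eqref{VD}, \eqref{Tail}, \eqref{Poinc} and \eqref{Gard}. We use the following standard facts on regular symmetric Dirichlet forms, see \cite{FOT}.
\begin{itemize}
\item $\cF_b$ is an algebra, Lipschitz functions vanishing at $0$ operate on $\cF$, and the lattice operations are continuous in $\cF$.
\item Every compact subset of an open set has a cutoff function in $\cF\cap C_c(X)$.
\item Elements of $\cF$ have quasi-continuous versions, which we always take. An inequality between them that holds a.e.\ on an open set holds there outside a polar set.
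\item $\Gamma(u)$ charges no polar set, and $\Gamma^c(u\wedge k)=1_{\{u<k\}}\Gamma^c(u)$.
\end{itemize}

All assumptions are invariant under rescaling of the distance, the measure and the time. We call a ball $B_R$ with $R\le\oR$ \emph{normalized} if we have rescaled so that $R=1$ and $\mu(B_1)=1$. By \eqref{VD} there is then $n\ge1$ with $\mu(B_\rho(x))\ge c\rho^n$ for $x\in B_2$ and $\rho\le1$. The letter $U$ always denotes a ball.

\subsection{Weak solution concept}
Let $V(U)$ be the set of bounded measurable $u:X\to\R$ such that $\chi u\in\cF$ for some $\chi\in\cF\cap C_c(X)$ with $0\le\chi\le1$ and $\chi=1$ near $\overline U$. For $u\in V(U)$ and $v\in\cF_U$ we put
\[
\cE(u,v)=\cE(\chi u,v)-2\iint v(x)(1-\chi(y))u(y)K(x,y)\d y\d x .
\]
By \eqref{eq:local}, this does not depend on $\chi$, extends the given form, and satisfies $\cE(1,v)=0$.

\begin{definition}
Let $f\in L^\infty(I\times U)$. A bounded measurable $u:I\times X\to\R$ is a \emph{supersolution} in $I\times U$ if $t\mapsto u(t)$ is locally absolutely continuous in $L^2(U)$ and, for a.e.\ $t$, we have $u(t)\in V(U)$ and
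\[
(\partial_tu(t),v)+\cE(u(t),v)\ge(f(t),v)\qquad\text{for all }0\le v\in\cF_U .
\]
It is a \emph{solution} if equality holds. Nonnegative means nonnegative on $I\times X$.
\end{definition}

The regularity in time is only a convenience, since the equation is preserved by mollification in $t$.

\subsection{Auxiliary results}
Throughout, $\lambda>0$ and $\lambda\ge\oR^{-\alpha}$. Put $\cE_\lambda(u,v)=\cE(u,v)+\lambda(u,v)$ and $\cE_\lambda(v)=\cE_\lambda(v,v)$. By \eqref{Gard}, $\cE_\lambda(v)\ge\Lambda^{-1}\cE^s(v,v)+\frac\lambda2\|v\|_2^2$. The Cauchy--Schwarz inequality for the symmetric part of $\cE_\lambda$ reads
\begin{equation}\label{eq:CS}
\cE_\lambda(u,v)+\cE_\lambda(v,u)\le2\,\cE_\lambda(u)^{1/2}\cE_\lambda(v)^{1/2}.
\end{equation}

Let $\Theta\in C^2$ be concave with $\Theta(0)=0$. For $\Phi=\Theta$, the right side of \eqref{eq:chain} equals $-\int v\d\sigma_\Theta(u)$ for a nonnegative measure $\sigma_\Theta(u)$. Since $\Theta(s)\ge s\Theta'(s)$,
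\begin{equation}\label{eq:concave}
\cE_\lambda(\Theta(u),v)\ge\cE_\lambda(u,\Theta'(u)v)+\int v\d\sigma_\Theta(u),\qquad u\in\cF_b,\ 0\le v\in\cF_b .
\end{equation}
We call $u\in\cF$ \emph{$\lambda$-superharmonic} in $U$ if $\cE_\lambda(u,v)\ge0$ for all $0\le v\in\cF_U$. If also $u\in\cF_U$, we call $u$ a \emph{potential}.

\begin{lemma}\label{lem:trunc}
Let $u\in\cF$ and $k\ge0$.
\begin{itemize}
\item[(i)] $\cE(u,(u-k)_+)\ge\cE((u-k)_+,(u-k)_+)$.
\item[(ii)] If $u$ is bounded and $\lambda$-superharmonic in $U$, then so is $u\wedge k$.
\end{itemize}
\end{lemma}

\begin{proof}
By truncation we may assume that $u$ is bounded. Take convex $\Phi_j\in C^2$ with $\Phi_j(0)=0$, $0\le\Phi_j'\le1$, $\Phi_j'=1$ on $[k,\infty)$, and $\Phi_j(s)\to(s-k)_+$. Then $\Phi_j(u)\to(u-k)_+$ weakly in $\cF$. For $v=(u-k)_+$ we have $\Phi_j'(u)v=v$, so \eqref{eq:chain} gives $\cE(u,v)\ge\cE(\Phi_j(u),v)$. This proves (i). For (ii), use \eqref{eq:concave} with $\Theta(s)=s-\Phi_j(s)$.
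\end{proof}

Part (i) gives the \emph{maximum principle}: if $z\in\cF$, $k\ge0$ and $\cE_\lambda(z,(z-k)_+)\le0$, then $z\le k$.

Let $G^U_\lambda$ and $P^U_t$ be the resolvent and the analytic semigroup of $(\cE,\cF_U)$ on $L^2(U)$. Thus $\cE_\lambda(G_\lambda^Uf,v)=(f,v)$ for $v\in\cF_U$. By Lemma \ref{lem:trunc}(i), potentials are nonnegative, and the operators $\lambda G^U_\lambda$ and $P_t^U$ preserve the inequalities $0\le f\le1$. For $f\ge0$, the function $G^U_\lambda f$ increases with $U$ and decreases with $\lambda$. For $0\le W\in L^\infty(U)$, the Lax--Milgram lemma and the maximum principle give $\phi\in\cF_U$ with
\begin{equation}\label{eq:pen}
\phi=G^U_\lambda\big(W(1-\phi)\big),\qquad0\le\phi\le1 .
\end{equation}

\begin{lemma}\label{lem:comp}
Let $u$ be a nonnegative supersolution in $I\times U$. Let $s\in I$ and $0\le g\le u(s)$. Then $u(t)\ge P^U_{t-s}g-(t-s)\|f\|_\infty$ for $t>s$. In particular, $P_t^Ug$ increases with $U$.
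\end{lemma}

\begin{proof}
The function $z=P^U_{t-s}g-u(t)-(t-s)\|f\|_\infty$ is nonpositive outside $U$. Hence $z_+=(\chi z)_+\in\cF_U$ and $\cE(z,z_+)\ge\cE(\chi z,z_+)\ge\cE(z_+,z_+)$. Therefore $\frac{\mathrm d}{\mathrm dt}\|z_+\|_2^2\le\oR^{-\alpha}\|z_+\|_2^2$, and $z_+=0$.
\end{proof}

\begin{lemma}\label{lem:smooth}
Let $B_1$ be normalized and $U\subset B_2$. There are $C,N_1,\nu>0$ such that, for $0<t\le1$ and $D\subset U$,
\[
\|P^U_tg\|_\infty\le Ct^{-N_1}\|g\|_2,\qquad\|G_1^U1_D\|_\infty\le C\mu(D)^\nu .
\]
\end{lemma}

\begin{proof}
Let $v\in\cF_U$. Cover $B_2$ by balls of radius $\rho\le1$ with bounded overlap. By \eqref{Poinc},
\[
\|v\|_2^2\le C\rho^\alpha\cE^s(v,v)+C\rho^{-n}\mu(\{v\ne0\})\|v\|_2^2 .
\]
Choosing $\rho$, we get $\|v\|_2^2\le C\mu(\{v\ne0\})^{\alpha/n}\cE_1(v)$. This is trivial when $\mu(\{v\neq0\})\ge c$.

Let $u(s)=e^{-s}P_s^Ug$. Then $\frac12\frac{\mathrm d}{\mathrm ds}\|(u-k)_+\|_2^2\le-\cE_1((u-k)_+)$ for $k\ge0$. Put $k_j=(1-2^{-j})k$, $t_j=(1-2^{-j})t$ and $y_j=\|(u(t_j)-k_j)_+\|_2^2$. For $s\ge t_j$ we have $\mu(\{u(s)>k_{j+1}\})\le4^{j+1}y_j/k^2$. Hence
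\[
(t_{j+1}-t_j)\,y_{j+1}\le\int_{t_j}^{t_{j+1}}\|(u-k_{j+1})_+\|_2^2\d s\le C(4^jy_j/k^2)^{\alpha/n}y_j .
\]
So $y_j\to0$ if $k^2=Ct^{-n/\alpha}\|g\|_2^2$. This proves the first estimate. The second follows from $G_1^U1_D\le t+Ct^{-N_1}\mu(D)^{1/2}$.
\end{proof}

\section{Capacity estimates for nonsymmetric forms}\label{sec:cap}

\subsection{A substitute for the sector condition}
For measurable $A\subset U$ we use the classical definition
\[
\Cp_\lambda(A,U)=\sup\Big\{\int_Af\d x:\ 0\le f\in L^2(U),\ G^U_\lambda f\le1\Big\}.
\]
This quantity is monotone and subadditive in $A$. It decreases with $U$ and increases with $\lambda$.

\begin{lemma}\label{lem:cap}
\begin{itemize}
\item[(i)] If $\Cp_\lambda(A,U)<\infty$, there is a potential $\phi$ with $0\le\phi\le1$, $\phi=1$ a.e.\ on $A$, and $|\cE_\lambda(\phi,v)|\le\Cp_\lambda(A,U)\|v\|_\infty$ for all bounded $v\in\cF_U$.
\item[(ii)] Let $\tau\in\cF_U$, $0\le\tau\le1$ and $\tau=1$ a.e.\ on $A$. Suppose that
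\[
|\cE_\lambda(\tau,v)|\le M\|v\|_\infty+M^{1/2}\cE_\lambda(v)^{1/2}\qquad\text{for all bounded }v\in\cF_U .
\]
Then $\Cp_\lambda(A,U)\le27M$.
\item[(iii)] Let $\sigma$ be a measure that charges no polar set. Suppose that there is $w\in\cF$ with $0\le w\le M$ and $\int v\d\sigma\le\cE_\lambda(w,v)$ for all bounded $0\le v\in\cF_U$. Then every potential $\phi$ satisfies
\[
\sigma(\{\phi\ge1\})\le4M\cE_\lambda(\phi).
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $\phi_j$ solve \eqref{eq:pen} with $W=j1_A$. By definition, $j\int_A(1-\phi_j)\d x\le\Cp_\lambda(A,U)$. So $\phi_j$ satisfies the stated inequality, and in particular $\cE_\lambda(\phi_j)\le\Cp_\lambda(A,U)$. Take a weak limit in $\cF$.

(ii) The choice $v=\tau$ gives $\cE_\lambda(\tau)\le4M$. Let $f\ge0$ with $G_\lambda^Uf\le1$. Put $u=G_\lambda^U(1_Af)$ and $m=\int_Af\d x$. Then $0\le u\le1$ and $\cE_\lambda(u)\le m$. By \eqref{eq:CS},
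\[
m=\cE_\lambda(u,\tau)\le4\sqrt{mM}-\cE_\lambda(\tau,u)\le5\sqrt{mM}+M .
\]

(iii) Put $A=\{\phi\ge1\}$. The hypothesis extends to all $0\le v\in\cF_U$. So $\sigma(A)<\infty$, and $v\mapsto\int_Av\d\sigma$ is continuous on $\cF_U$. Write this functional as $\cE_\lambda(u,\cdot)$ with $u\in\cF_U$. The maximum principle gives $0\le u\le w\le M$. Hence $\cE_\lambda(u)\le M\sigma(A)$. Since $\cE_\lambda(\phi,u)\ge0$, inequality \eqref{eq:CS} yields
\[
\sigma(A)\le\cE_\lambda(u,\phi)\le2(M\sigma(A))^{1/2}\cE_\lambda(\phi)^{1/2}.\qedhere
\]
\end{proof}

By (i) and (ii), condition \eqref{Cap} is equivalent to
\begin{equation}\label{eq:cap}
\Cp_{r^{-\alpha}}(B_r,B_{2r})\le Cr^{-\alpha}\mu(B_r),\qquad r\le\oR .
\end{equation}
In the rest of this section we assume \eqref{Cap}. We let $B_1$ be normalized, $U=B_2$ and $\lambda=1$. By (i) and (iii), every measure $\sigma$ as in (iii) satisfies
\begin{equation}\label{eq:mass}
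\sigma(B_1)\le CM .
\end{equation}

\subsection{A substitute for the Caccioppoli inequality}
Let $0\le u\in\cF_b$ be $1$-superharmonic in $B_2$. For $k,r\in[\frac12,1]$ put
\[
\sigma_k=1_{\{u<k\}}\Gamma(u\wedge k),\qquad E(k,r)=\sigma_k(B_r),\qquad Y(k,r)=\int_{B_r}(k-u)_+\d x .
\]
Both $E$ and $Y$ are nondecreasing in $k$ and $r$. Apply \eqref{eq:concave} to $u\wedge k$ with $\Theta(s)=s-s^2/2$, for which $\sigma_\Theta=\Gamma$. Lemma \ref{lem:trunc}(ii) and Lemma \ref{lem:cap}(iii) give
\begin{equation}\label{eq:energycap}
\sigma_k(\{\phi\ge1\})\le2\cE_1(\phi)\qquad\text{for every potential }\phi .
\end{equation}
A pair $(x,y)$ contributes to $\cE_B^\wedge(u\wedge k)$ only if $u(x)<k$ or $u(y)<k$. Hence, for every ball $B$,
\begin{equation}\label{eq:wedge}
\cE_B^\wedge(u\wedge k)\le2\sigma_k(B).
\end{equation}

\begin{lemma}\label{lem:rec}
There are $C,N,\beta>0$ such that, for $\delta>0$ and $k,r\in[\frac12+\delta,1]$,
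\[
E(k-\delta,r-\delta)\le C\delta^{-N}Y(k,r)^\beta E(k,r).
\]
\end{lemma}

\begin{proof}
Write $E=E(k,r)$ and $Y=Y(k,r)$. Let $|x|$ denote the distance from $x$ to the center of $B_1$. If $Y=0$, then $E=0$. If $Y\ge c\delta^{N_0}$, the claim follows from monotonicity. So we may assume $0<Y\le c\delta^{N_0}$, with $c$ as small and $N_0$ as large as needed below. Put
\[
\eps=Y^{1/(2n)}\le\delta/100,\qquad\theta=\tfrac12(\alpha\wedge1).
\]
Let $g\in\cF\cap C_c(X)$ be close to $u\wedge k$ in $\cF$. We write $o(1)$ for quantities that tend to zero as $g\to u\wedge k$, with $u,k,r,\delta$ fixed.

\emph{Step 1: Covering the sublevel set.}
Put $w=k-g$ and
\[
S=\{x:|x|\le r-\delta/4,\ w(x)\ge\delta/8\}.
\]
This set is compact. For $x\in S$ we have $[w]_{B_\eps(x)}\le C\eps^{-n}(Y+o(1))\le\delta/16$, while $[w]_{B_\rho(x)}\to w(x)$ as $\rho\to0$. By telescoping, some $\rho=2^{-j}\eps$ with $j\ge0$ satisfies
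\[
\big|[w]_{B_{\rho/2}(x)}-[w]_{B_\rho(x)}\big|\ge c\delta(\rho/\eps)^{\theta/2}.
\]
By \eqref{VD}, \eqref{Poinc} and \eqref{eq:wedge},
\[
\rho^{\theta-\alpha}\mu(B_\rho(x))\le C\delta^{-2}\eps^\theta\big(\sigma_k+\Gamma(g-u\wedge k)\big)(B_\rho(x)).
\]
By compactness and Vitali's lemma, we can select finitely many disjoint balls $B_{\rho_i}(x_i)\subset B_r$ of this kind such that the balls $B^i=B_{3\rho_i}(x_i)$ cover $S$. With $a_i=\rho_i^{-\alpha}\mu(B^i)$ we obtain
\[
\sum_i\rho_i^\theta a_i\le C\delta^{-2}\eps^\theta(E+o(1)).
\]

\emph{Step 2: Choosing a sphere.}
For $s\in(r-\delta,r-\delta/2)$ put $d_i=\big||x_i|-s\big|$. Since $\theta<1$, the mean of $d_i^{-\theta}$ over these $s$ is at most $C/\delta$. So we can fix $s$ with
\begin{equation}\label{eq:m}
m:=\sum_ia_i(\rho_i/d_i)^\theta\le C\delta^{-3}\eps^\theta(E+o(1)).
\end{equation}
Call $B^i$ \emph{near} if $d_i\le6\rho_i$, and \emph{far} otherwise. Every point $x$ of a far ball satisfies $\big||x|-s\big|\ge d_i/2$, and the ball lies either inside or outside $B_s$.

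Let $A_1$ be the union of the near balls. By \eqref{eq:cap} and monotonicity, $\Cp_1(B^i,U)\le Ca_i$. Hence $\Cp_1(A_1,U)\le Cm$.

Let $A_2=B_1\cap\{|g-u\wedge k|>\delta/8\}$, and let $\tau$ be a cutoff function for $B_1$ in $B_2$. The function $\tau\wedge(8\delta^{-1}|g-u\wedge k|)$ equals $1$ on $A_2$ and tends to zero in $\cF$. Since $\cE$ is continuous, Lemma \ref{lem:cap}(ii) gives $\Cp_1(A_2,U)=o(1)$.

Let $\phi_1$ be the potential from Lemma \ref{lem:cap}(i) for $A_1\cup A_2$. Then $\cE_1(\phi_1)\le Cm+o(1)$.

\emph{Step 3: Cutting along the sphere.}
Put $l=k-\delta/4$ and $Z=(l-u-\phi_1)_+$. Almost every $x\in B_{r-\delta/4}$ with $Z(x)>0$ lies outside $A_1\cup A_2$ and satisfies $u(x)<l$. So it lies in $S$, and therefore in a far ball. There are finitely many far balls. Hence $Z=0$ a.e.\ on $\{\big||x|-s\big|<\zeta\}$ for some $\zeta>0$. Multiplying $Z$ by a cutoff function, we see that $z=1_{B_s}Z$ belongs to $\cF_b$ and has compact support in $B_s$.

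The function $(u+\phi_1)\wedge l$ is $1$-superharmonic in $U$, and
\[
q:=z+(u+\phi_1)\wedge l=l-1_{X\setminus B_s}Z
\]
is constant on $B_s$. Let $v\in\cF$ with $0\le v\le z$. By \eqref{eq:local} and \eqref{Tail},
\begin{equation}\label{eq:z}
\cE_1(z,v)\le\cE_1(q,v)=\int v(x)\Big(l+2\int_{X\setminus B_s}Z(y)K(x,y)\d y\Big)\mathrm dx\le\int v\,(W+C_1\delta^{-\alpha})\d x .
\end{equation}
Here
\[
W(x)=2\cdot1_{B_s}(x)\sum_i\int_{B^i}K(x,y)\d y,
\]
and the sum runs over the far balls outside $B_s$. The term $C_1\delta^{-\alpha}$ accounts for $l$ and for the points $y\notin B_{r-\delta/4}$. We use $K\le2K_s$ and \eqref{Tail}, once in each variable. This shows that $W$ is bounded and that
\[
\int W\d x\le C\sum_{i\text{ far}}\mu(B^i)d_i^{-\alpha}=C\sum_{i\text{ far}}a_i(\rho_i/d_i)^\alpha\le Cm .
\]

\emph{Step 4: Comparison.}
Let $\phi_2$ be twice the solution of \eqref{eq:pen}, so that $\phi_2=G_1^U(W(2-\phi_2))$. It is a potential, and $\cE_1(\phi_2)\le\int W\d x\le Cm$. Let $\phi_3=C_1\delta^{-\alpha}G_1^U1_{\{z>0\}}$. Since $\mu(\{z>0\})\le4Y/\delta$, Lemma \ref{lem:smooth} and the smallness of $Y$ give $\phi_3\le\delta/4$.

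Use \eqref{eq:z} with $v=(z-\phi_2-\phi_3)_+$. On $\{v>0\}$ we have $\phi_2<z\le1$. Therefore
\[
\cE_1(z-\phi_2-\phi_3,v)\le\int v\,W(\phi_2-1)\d x\le0 .
\]
The maximum principle gives $z\le\phi_2+\delta/4$. Thus $l-u\le\phi_1+\phi_2+\delta/4$ on $B_s$, outside a polar set. In particular, $\phi_1+\phi_2\ge\delta/2$ on $B_s\cap\{u<k-\delta\}$, outside a polar set. By \eqref{eq:energycap} at the level $k-\delta$, and by \eqref{eq:m},
\[
E(k-\delta,r-\delta)\le8\delta^{-2}\cE_1(\phi_1+\phi_2)\le C\delta^{-5}\eps^\theta E+o(1).
\]
Let $g\to u\wedge k$. The claim follows with $\beta=\theta/(2n)$.
\end{proof}

\begin{proposition}\label{prop:DG}
There is $\eps_0>0$ with the following property. If $0\le u\in\cF_b$ is $1$-superharmonic in $B_2$ and $\mu(B_1\cap\{u<1\})\le\eps_0$, then $u\ge\frac12$ a.e.\ in $B_{1/2}$.
\end{proposition}

\begin{proof}
Put $r_j=\frac12+2^{-j-1}$, $E_j=E(r_j,r_j)$ and $Y_j=Y(r_j,r_j)$. We have $Y_0\le\eps_0$, and $E_0\le C$ by \eqref{eq:mass}. Lemma \ref{lem:rec} gives $E_1\le C\eps_0^\beta$.

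If $\eps_0$ is small, then $(r_j-u)_+$ vanishes on half of $B_{r_j}$. So $Y_j\le CE_j^{1/2}$ by \eqref{Poinc} and \eqref{eq:wedge}. Lemma \ref{lem:rec} now gives $E_{j+1}\le C2^{Nj}E_j^{1+\beta/2}$. For small $\eps_0$ it follows that $E_j\to0$. Hence $Y_j\to0$.
\end{proof}

\section{Weak parabolic Harnack inequalities}\label{sec:wHI}

We assume \eqref{Cap} up to the end of the proof of Proposition \ref{prop:lower}.

\begin{lemma}[survival estimate]\label{lem:surv}
There is $\eta_0\in(0,1)$ such that $P_t^{B_r}1\ge\eta_0$ on $B_{r/2}$ for all $r\le\oR$ and $t\le\eta_0r^\alpha$.
\end{lemma}

\begin{proof}
Let $B_1$ be normalized and $w=G_1^{B_2}1$. For $\xi>0$ put $\Theta(s)=s/(s+\xi)$. By \eqref{eq:concave}, $\cE_1(\Theta(w),v)\ge\int\Theta'(w)v\d x$ for bounded $0\le v\in\cF_{B_2}$. Hence \eqref{eq:mass} gives
\[
\mu(B_1\cap\{w<\xi\})\le4\xi\int_{B_1}\Theta'(w)\d x\le C\xi .
\]
Fix $\xi$ with $C\xi\le\eps_0$. Proposition \ref{prop:DG}, applied to $w/\xi$, gives $w\ge\xi/2$ on $B_{1/2}$. Since $P_t^{B_2}1$ is nonincreasing in $t$, we have $w\le t+P_t^{B_2}1$. So $P_t^{B_2}1\ge\xi/4$ on $B_{1/2}$ for $t\le\xi/4$. Apply this to the balls $B_{r/4}(x)$ with $x\in B_{r/2}$.
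\end{proof}

\begin{lemma}[expansion of positivity]\label{lem:exp}
Let $0<\eta\le\eta_0/4$. There are $\eps_\eta,c_\eta>0$ with the following property. Let $u(t)=P_t^Ug$ with $0\le g\le1$. Let $B_{2r}\subset U$, $r\le\oR$ and $t_1,h>0$.
\begin{itemize}
\item[(i)] If $\mu(B_r\cap\{u(t_1)<h\})\le\eps_\eta\mu(B_r)$, then $u\ge\eta_0h/2$ on $[t_1+\eta r^\alpha,t_1+\eta_0r^\alpha]\times B_{r/2}$.
\item[(ii)] If $\mu(B_r\cap\{u(t)\ge h\})\ge\eta\mu(B_r)$ for all $t\in[t_1,t_1+\eta r^\alpha]$, then $u\ge c_\eta h$ on $[t_1+2\eta r^\alpha,t_1+\eta_0r^\alpha]\times B_{r/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
Normalize $B_r$ and put $\tilde u(t)=u(t_1+t)/h$.

(i) Let $D=B_1\cap\{\tilde u(0)<1\}$. Then $\tilde u(t)\ge P_t^{B_1}1-P_t^{B_1}1_D$. Apply Lemmas \ref{lem:surv} and \ref{lem:smooth}.

(ii) For small $\xi>0$ put
\[
\Theta(s)=\log\frac{s+\xi}{\xi(s+1)},\qquad\ell=\log\frac1\xi .
\]
On $[0,\infty)$ the function $\Theta$ is increasing, $0\le\Theta\le\ell$ and $(\Theta')^2\le-\Theta''$. Moreover, $\Theta(1)-\Theta(\xi)\ge\ell-\log4$. By the Cauchy--Schwarz inequality, as in \cite[Lemma 3.1]{KW1},
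\[
(\Theta(b)-\Theta(a))^2\le(b-a)(\Theta'(a)-\Theta'(b)).
\]
Adding the contributions of $(x,y)$ and $(y,x)$ in \eqref{eq:chain}, we obtain
\begin{equation}\label{eq:log}
\cE^\wedge_{B_1}(\Theta(\tilde u))\le\sigma_\Theta(\tilde u)(B_1).
\end{equation}

For bounded $0\le v\in\cF_{B_2}$, the equation and \eqref{eq:chain} give
\[
\frac{\mathrm d}{\mathrm dt}(\Theta(\tilde u),v)+\cE(\Theta(\tilde u),v)=\int v\d\sigma_\Theta(\tilde u).
\]
Put
\[
w=\int_0^\infty e^{-t}\Theta(\tilde u(t))\d t,\qquad\sigma=\int_0^\infty e^{-t}\sigma_\Theta(\tilde u(t))\d t .
\]
The first integral converges in $\cF$, because $\|\tilde u(t)\|_\cF=O(e^{t/2})$. Integration by parts in $t$ gives $\int v\d\sigma\le\cE_1(w,v)$. Since $0\le w\le\ell$, estimate \eqref{eq:mass} yields $\sigma(B_1)\le C\ell$. So at some time $t_*\in(0,\eta)$ the right side of \eqref{eq:log} is at most $C\ell/\eta$. By \eqref{Poinc} and the hypothesis,
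\[
\eta\,\mu(B_1\cap\{\tilde u(t_*)<\xi\})\,(\ell-\log4)^2\le C\ell/\eta .
\]
Choose $\xi$ so small that this measure is at most $\eps_\eta$. Then apply (i) at the time $t_1+t_*$.
\end{proof}

\begin{proposition}\label{prop:lower}
Let $B_1$ be normalized. There are $c,N>0$ such that, for all measurable $A\subset B_{1/2}$,
\[
P_t^{B_2}1_A\ge c\,\mu(A)^N\quad\text{on }B_{1/2},\qquad\tfrac12\le t\le2 .
\]
\end{proposition}

\begin{proof}
Put $a=\mu(A)>0$, $u(t)=P_t^{B_2}1_A$ and $u_0(t)=P_t^{B_{3/4}}1_A\le u(t)$. Fix $\eta>0$ with
\[
(3+2^\alpha)\eta\le\eta_0,\qquad\eta\le\Lambda^{-3},\qquad16\eta\le1-2^{-\alpha}.
\]

\emph{Step 1: Some mass survives.}
Cover $B_{1/2}$ by balls of radius $1/8$. By \eqref{eq:cap} we get $\Cp_1(B_{1/2},B_{3/4})\le C$. By the definition of capacity, $\|G_1^{B_{3/4}}1_A\|_\infty\ge2c_1a$ for some $c_1\le\frac14$. This norm is at most $t+\|u_0(t)\|_\infty$ for every $t$. Hence $\|u_0(c_1a)\|_\infty\ge c_1a$. By Lemma \ref{lem:smooth},
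\[
\|u_0(s)\|_2\ge h:=ca^{N_1+1}\qquad\text{for }s\le c_1a/2 .
\]
By \eqref{Gard}, $\int_0^1\cE^s(u_0,u_0)\d t\le Ca$. So we can fix $s\in(0,c_1a/2)$ such that $v=u_0(s)$ satisfies $\cE^s(v,v)\le C$.

\emph{Step 2: Clustering.}
Cover $B_{3/4}$ by balls $B^i=B_\rho(x_i)$ with bounded overlap, where $x_i\in B_{3/4}$ and $\rho=2^{-J}\le\frac14$. Put $v_i=[v]_{B^i}$ and $D_i=\int_{B^i}(v-v_i)^2\d x$. Then
\[
\sum_i\big(\mu(B^i)v_i^2+D_i\big)\ge h^2,\qquad\sum_i\mu(B^i)\le C,\qquad\sum_iD_i\le C\rho^\alpha .
\]
Take $\rho^\alpha$ comparable to a small multiple of $\eps_\eta h^2$. Then $J\le C\log(2/a)$. For small $c>0$, some $i$ must satisfy
\[
\mu(B^i)v_i^2\ge ch^2\mu(B^i)+4D_i/\eps_\eta .
\]
By Chebyshev's inequality, $\mu(B^i\cap\{v<v_i/2\})\le\eps_\eta\mu(B^i)$.

\emph{Step 3: Expansion.}
Let $H(r,t,k)$ be the statement that $u\ge k$ on $[t,t+\eta(2r)^\alpha]\times B_{r/2}(x_i)$. Lemma \ref{lem:exp}(i) gives $H(\rho,s+\eta\rho^\alpha,ch)$. For $r\le\frac14$, Lemma \ref{lem:exp}(ii) for the ball $B_{2r}(x_i)$ shows that
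\[
H(r,t,k)\quad\text{implies}\quad H\big(2r,\,t+2\eta(2r)^\alpha,\,c_\eta k\big).
\]
After $J-1$ steps we have $u\ge ca^N$ on $[t',t'+\eta]\times B_{1/4}(x_i)$, where $t'+2\eta\le\frac12$. The ball $B_{1/4}(x_i)$ lies in $B_1$ and has measure at least $\Lambda^{-3}$. So Lemma \ref{lem:exp}(ii) for $B_1$ gives $u\ge ca^N$ on $[t'+2\eta,t'+4\eta]\times B_{1/2}$. Each further application for $B_1$ extends this time interval by $2\eta$. A bounded number of applications reaches the time $2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, (i) $\Rightarrow$ (ii)]
Normalize $B_R$. Let $m$ be the infimum in \eqref{eq:wHI} plus $2\|f\|_\infty$. For $s\in(t_0-1,t_0)$ and $k>0$ put $A=B_{1/2}\cap\{u(s)>k\}$. Lemma \ref{lem:comp} with $g=k1_A$ and Proposition \ref{prop:lower} give $ck\mu(A)^N\le m$. Integration in $k$ yields \eqref{eq:wHI} with $p=1/(2N)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, (ii) $\Rightarrow$ (i) and (iv) $\Rightarrow$ (i)]
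Let $R\le\oR$, $\lambda=R^{-\alpha}$ and $w=\lambda G_\lambda^{B_{2R}}1$. The function
\[
u(t)=1-e^{\lambda t}(1-w)
\]
is a nonnegative solution in $(-2R^\alpha,0)\times B_{2R}$ with $f=0$. It is at least $1-e^{-1}$ for $t\le-R^\alpha$, and it tends to $w$ as $t\to0$. So either Harnack inequality gives $w\ge c$ on $B_{R/4}$.

Now let $r\le\oR$ and $\lambda=r^{-\alpha}$. Apply this bound with $R=r/2$ around each point of $B_r$. By monotonicity of the resolvent, the potential $\phi=C\lambda G_\lambda^{B_{2r}}1$ is at least $1$ on $B_r$. Also $\cE_\lambda(\phi)\le C\lambda\mu(B_{2r})$. Let $f\ge0$ with $G_\lambda^{B_{2r}}f\le1$. Lemma \ref{lem:cap}(iii) with $\sigma=f\mu$ gives $\int_{B_r}f\d x\le4\cE_\lambda(\phi)$. This proves \eqref{eq:cap}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
By Theorem \ref{thm:main}, $\cE$ satisfies \eqref{Cap}. Let $\tau$ be the cutoff function for $B_r$. Put $\lambda=r^{-\alpha}$ and $M=\lambda\mu(B_r)$. By \eqref{Gard}, we have $\|\tau\|_*^2\le C\cE_\lambda(\tau)\le CM$ and $\|v\|_*^2\le C\cE'_\lambda(v)$. Hence, for bounded $v\in\cF_{B_{2r}}$,
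\[
|\cE'_\lambda(\tau,v)|\le CM\|v\|_\infty+CM^{1/2}\cE'_\lambda(v)^{1/2}.
\]
By Lemma \ref{lem:cap}(ii), $\cE'$ satisfies \eqref{eq:cap}. Apply Theorem \ref{thm:main} to $\cE'$.
\end{proof}

\section{Pointwise regularity estimates}\label{sec:pointwise}

In this section we assume \eqref{eq:wHI}. The arguments are standard. Part (iii) of Theorem \ref{thm:main} follows from the next lemma, applied around each point of $I_{R/2}(t_0)\times B_R$ with $r=cR$.

\begin{lemma}\label{lem:osc}
Let $r\le\oR$, and let $u$ be a solution with $f=0$ in $(-2r^\alpha,0)\times B_{2r}$. For $\rho\le r$, the oscillation of $u$ on $(-\rho^\alpha,0)\times B_\rho$ is at most $C(\rho/r)^\gamma\|u\|_\infty$.
\end{lemma}

\begin{proof}
We may assume $0\le u\le1$. Put $\kappa=\frac18\wedge4^{-1/\alpha}$, $r_j=\kappa^jr$ and $Q_j=(-2r_j^\alpha,0)\times B_{4r_j}$. We construct nested intervals $[m_j,m_j+\kappa^{\gamma j}]$ that contain the values of $u$ on $Q_j$, starting with $[0,1]$.

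Suppose this is done up to $j$. Let $v$ be $\kappa^{-\gamma j}(u-m_j)$ or one minus this function. Choose it so that $v\ge\frac12$ on at least half of $B_{r_j/2}$ at the time $-\frac32r_j^\alpha$. For times in $(-2r_j^\alpha,0)$ we have $v_-\le\kappa^{-\gamma i}-1$ on $B_{4r_{j-i}}$, where $0\le i\le j$. For $i=j$ this holds on all of $X$. So $v_+$ is a supersolution in $(-2r_j^\alpha,0)\times B_{2r_j}$ with $f=-2\int v_-(y)K(\cdot,y)\d y$. By \eqref{Tail},
\[
r_j^\alpha\|f\|_\infty\le C\sum_{i\ge1}(\kappa^{-\gamma i}-1)\kappa^{\alpha(i-1)},
\]
which tends to zero with $\gamma$. For small $\gamma$, inequality \eqref{eq:wHI} gives $v\ge c$ on $Q_{j+1}$, with $c$ independent of $\gamma$. If also $\kappa^\gamma\ge1-c$, we obtain the next interval.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, (ii) $\Rightarrow$ (iv)]
Normalize $B_R$, let $t_0=0$, and take the continuous version of $u$. Put $Y=\sup_{-1<s<0}\|u(s)\|_{L^p(B_{1/2})}$. For $0\le\rho\le\frac14$, let $M(\rho)$ be the supremum of $u$ on $Q(\rho)=(-\frac12-\rho,0)\times B_{1/4+\rho}$.

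Let $\rho+\delta\le\frac14$ and $(t,x)\in Q(\rho)$. Put $r=c\delta^{1\vee1/\alpha}$, so that $(t-2r^\alpha,t)\times B_{4r}(x)\subset Q(\rho+\delta)$. Suppose that $K=0$, or that $r$ is at least the length of an edge. Then $1_{B_{4r}(x)}u$ is a solution in $(t-2r^\alpha,t)\times B_{2r}(x)$. For a small fixed $\xi>0$, Lemma \ref{lem:osc} gives
\[
u(t,x)\le\inf_{B_{\xi r}(x)}u(t)+\tfrac12M(\rho+\delta).
\]
If $r$ is smaller than the length of an edge, then $B_{\xi r}(x)=\{x\}$ and this is trivial. Hence $M(\rho)\le C\delta^{-N}Y+\frac12M(\rho+\delta)$. The usual iteration lemma gives $M(0)\le CY$. Now apply \eqref{eq:wHI}.
\end{proof}

\section{Examples}\label{sec:ex}

In the Euclidean examples, $\mu$ is the Lebesgue measure. We let $\tau\in C_c^\infty(B_{2r})$ be a cutoff function for $B_r$ with $|\nabla^j\tau|\le Cr^{-j}$ for $j\le2$.

\subsection{Nonsymmetric jumping kernels}
Let $0<\alpha<2$ and $\Gamma^c=0$, and let $\cF$ be the closure of $C_c^\infty(\R^d)$. Suppose that the form in \eqref{eq:op} extends continuously to $\cF$. Then \eqref{eq:chain} and \eqref{eq:local} hold, by direct computation for smooth functions and by approximation in general.

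\begin{proposition}\label{prop:jump}
Assume \eqref{Tail}, \eqref{Poinc} and \eqref{Gard}. The weak Harnack inequality and the H\"older estimate hold, with constants depending only on $d$, $\alpha$ and $\Lambda$, in each of the following cases.
\begin{itemize}
\item[(i)] The sector condition \eqref{eq:sector} holds.
\item[(ii)] For $r\le\oR$, the function $b_r(x)=\pv\int_{B_r(x)}(y-x)K_a(x,y)\d y$ exists as a limit in $L^1_{loc}$, and $\int_{B_{2r}}|b_r|\d x\le\Lambda r^{d+1-\alpha}$ for all balls.
\item[(iii)] $\alpha<1$.
\end{itemize}
\end{proposition}

\begin{proof}
By \eqref{Tail}, $\int(|x-y|^2\wedge r^2)K_s(x,y)\d y\le Cr^{2-\alpha}$. So $\cE^s(\tau,\tau)\le Cr^{d-\alpha}$. In case (i), Lemma \ref{lem:cap}(ii) gives \eqref{eq:cap}. In case (ii), Taylor's formula and $|K_a|\le K_s$ give
\[
\cE(\tau,v)=\cE^s(\tau,v)+\int gv\d x,\qquad|g|\le Cr^{-\alpha}+Cr^{-1}|b_r|,
\]
and Lemma \ref{lem:cap}(ii) applies again. In case (iii), \eqref{Tail} gives $|b_r|\le Cr^{1-\alpha}$.
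\end{proof}

Case (i) contains the kernels of \cite{KW1} discussed in Section \ref{sec:ass}. Case (ii) is the second cancellation condition of \cite{IS}, required only in the mean. The first cancellation condition of \cite{IS} implies \eqref{Gard}. So, given \eqref{Poinc}, both classes are instances of Theorem \ref{thm:main}. In all three cases $K_a$ may have the same order as $K_s$.

\subsection{Diffusions with drift}\label{sec:diff}
Let $\alpha=2$ and $Lu=\dv(a\nabla u)+b\cdot\nabla u$, with $a$ symmetric, bounded and uniformly elliptic. Assume that the form is continuous on $H^1(\R^d)$ and satisfies \eqref{Gard}. Suppose that $b=b_1+\dv D$, where $D\in BMO$ is an antisymmetric matrix field and $\int_{B_r}|b_1|\d x\le\Lambda r^{d-1}$ for all balls. Then, for bounded $v\in\cF_{B_{2r}}$,
\[
|\cE(\tau,v)|\le Cr^{d-2}\|v\|_\infty+Cr^{(d-2)/2}\|\nabla v\|_2 .
\]
So the parabolic Harnack inequality holds.

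For example, take $d=2$, $a=I$ and $b(x)=x/(1+|x|^2)$. Since $\dv b\ge0$, condition \eqref{Gard} holds with $\oR=\infty$. So the Harnack inequality holds at all scales. To see that \eqref{eq:sector} fails, let $0\ne\varphi\in C_c^\infty(1,2)$, $u=\varphi(T^{-1}\log|x|)$ and $v=\varphi'(T^{-1}\log|x|)$. As $T\to\infty$, both $\cE(u,u)$ and $\cE(v,v)$ tend to zero, while $\cE(u,v)\to-2\pi\int(\varphi')^2$.

\subsection{Nonreversible Markov chains}
Consider a continuous time chain on a graph that jumps along the edges with bounded total rate. Let $\mu$ be an invariant measure. Then $\cF=L^2(\mu)$, and \eqref{Tail} and \eqref{Gard} hold automatically with $\oR=\infty$. Hence, under \eqref{VD} and \eqref{Poinc}, the parabolic Harnack inequality with any walk dimension $\alpha$ is equivalent to \eqref{Cap}. Nothing is assumed about the cycles of the stationary flow.

\subsection{Role of the assumptions}\label{sec:sharp}
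\begin{itemize}
\item[(i)] Condition \eqref{Gard} cannot be dropped. Let $L=\Delta-\kappa x(1+|x|^2)^{-1}\cdot\nabla$ with $\kappa>d\ge2$. Then \eqref{Cap} holds at all scales, and the finite measure $\pi=(1+|x|^2)^{-\kappa/2}\mathrm dx$ is invariant. Let $u$ be the solution whose initial value is the indicator function of $B_{R/2}(0)\setminus B_{R/4}(0)$. Then $\int u(t)\d\pi\to0$ as $R\to\infty$, uniformly in $t$. This contradicts \eqref{eq:wHI}.
\item[(ii)] In \eqref{Poinc}, the kernel $K(x,y)\wedge K(y,x)$ cannot be replaced by $K_s$. For $K(x,y)=1_{\{y>x\}}(y-x)^{-1-\alpha}$ on $\R$ with $\alpha<1$, all assumptions would then hold. But a solution that vanishes initially on $(0,\infty)$ vanishes there at all times.
\item[(iii)] The exponent $p$ may have to be small. Let $d\ge3$ and $L=\Delta+\kappa x|x|^{-2}\cdot\nabla$ with $\kappa\ge2$. Then \eqref{Gard} holds, and \eqref{eq:sector} holds by Hardy's inequality. The solution $t^{-(d+\kappa)/2}e^{-|x|^2/(4t)}$ is not integrable on $(0,1)\times B_1$. Its translates in time show that \eqref{eq:wHI} fails for $p=1$, even with a mean in time in place of the supremum.
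\end{itemize}

\end{document}
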